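\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\com}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Witt}{\mathbb{W}}
\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\tmf}{\mathrm{tmf}}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ori}{\mathrm{or}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the divisibility of orbifold Witten genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the orbifold Witten genus of a string manifold with an action of a finite group, possibly twisted by an equivariant vector bundle, comes from a topological modular form. This establishes the divisibility by $24/\gcd(k,24)$, conjectured for supersymmetric field theories, for all finite orbifolds of sigma models and of free fermions. In particular, every global quotient string orbifold has the Witten genus of a smooth string manifold. The proof integrates over the twisted sectors in Morava $E$-theory, equivariantly for automorphisms of a supersingular elliptic curve.
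\end{abstract}

\maketitle

\section{Introduction}
Let
$$\MF_*=\Z[c_4,c_6,\Delta^{\pm1}]/(c_4^3-c_6^2-1728\Delta)$$
be the ring of weakly holomorphic integral modular forms, graded by weight, and let $\TMF$ be the periodic spectrum of topological modular forms. The natural map $\pi_d\TMF\to\MF_{d/2}$ is not surjective. By \cite[Proposition 4.6]{hopkins} and \cite{br}, its image is spanned by the forms
\begin{equation}\label{image}
\frac{24}{\gcd(k,24)}\,\Delta^k,\qquad c_4^{i+1}\Delta^k,\qquad 2c_4^ic_6\Delta^k\qquad (i\geq0,\ k\in\Z).
\end{equation}
Those with $k\geq 0$ span the image of the connective theory $\tmf$.

The conjectures of Segal and Stolz--Teichner \cite{st} predict that the elliptic genus of a two-dimensional field theory with $(0,1)$ supersymmetry lies in this image \cite{gppv,gjf,lp}. This prediction is called the {\em divisibility conjecture}. For a sigma model with a smooth target it follows from the string orientation of Ando--Hopkins--Rezk \cite{ahr}. This paper concerns orbifold targets.

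Let $G$ be a finite group, $M$ a closed smooth $G$-manifold, and $V$ a real $G$-vector bundle on $M$. The action need not be effective. Put
$$W=TM-V,\qquad d=\dim M-\mathrm{rank}\,V,$$
and assume that $d$ is even. A {\em string structure} on $W$ is a lift to $B\mathrm{String}$ of the map $M_{hG}\to BO$ classifying $W-d$ on the Borel construction. It determines the {\em orbifold Witten genus}
\begin{equation}\label{genus_intro}
Z(M,V,G)=\frac{1}{|G|}\sum_{gh=hg}Z_{g,h}.
\end{equation}
The term $Z_{g,h}$ is an integral of theta functions over the common fixed locus of $g$ and $h$. The string structure is needed to fix a root of unity on each component of this locus. The formula is given in (\ref{sector}).

Our main result is the divisibility conjecture for these genera.

\begin{theorem}\label{main}
For every $G$, $M$, $V$ and every string structure on $TM-V$, the genus $Z=Z(M,V,G)$ lies in the image of $\pi_d\TMF\to\MF_{d/2}$. In particular:
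\begin{enumerate}
\item the $q$-expansion of $Z$ has integer coefficients;
\item if $d\equiv4\pmod 8$, these coefficients are even;
\item if $d=24k$, the constant term of $\Delta^{-k}Z$ is divisible by $24/\gcd(k,24)$.
\end{enumerate}
\end{theorem}

For $V=0$ this gives a numerical McKay correspondence which does not require the quotient to have a resolution.

\begin{corollary}\label{mckay}
The genus $Z(M,0,G)$ is the Witten genus of a closed smooth string manifold of the same dimension as $M$.
\end{corollary}

When $M$ is a point, (\ref{genus_intro}) is, up to a power of the Dedekind eta function, the partition function of an orbifold of free fermions. Duncan's supermoonshine theory \cite{duncan} and its permutation orbifolds are of this kind; see Section \ref{section:fermions}. The conjecture has been tested on families of orbifolds by explicit computation in \cite{gjf,lp,akl}, and orbifolds by the Conway group are computed in \cite{aot}.

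Theta function formulas for twisted sectors appear in \cite{dlm,af,be}. The closest earlier results are due to Ando--French \cite{af} and Ganter \cite{ganter}. They study the sum over commuting pairs of $p$-power order by means of the character theory of \cite{hkr}, and Ganter proves its integrality using $K(2)$-local duality \cite{strickland}. We treat the $p$-parts of commuting pairs by their method. Another approach would be a string orientation of genuinely equivariant $\TMF$. Lin--Yamashita \cite{ly} construct one for certain connected groups. We do not use genuinely equivariant $\TMF$.

The conditions (\ref{image}) can be tested at a supersingular elliptic curve in each characteristic $p$. Two difficulties arise. The first is that the roots of unity in (\ref{genus_intro}) must be compared at all primes. In Section \ref{section:sectors} we show that a string representation of $(\Z/N)^2$ extends to a torus together with its string structure. This reduces the comparison to an identity between elliptic functions; see Section \ref{section:abelian}. The second difficulty is that Borel equivariant Morava $E$-theory does not see pairs of order prime to $p$, and these pairs do contribute modulo $24$. We add their fixed loci to the manifold and orient the result by a multiplicative transfer. This is possible because a nontrivial automorphism of $p$-power order of an elliptic curve fixes no nonzero point of order prime to $p$; see Section \ref{section:general}.

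\section{Twisted sectors}\label{section:sectors}
In this section we define $Z(M,V,G)$ as a function of a complex elliptic curve $C=\com/\Lambda$ with differential $\omega=dx$.

\subsection{Theta functions}\label{section:theta}
Let $\sigma$ be the Weierstrass sigma function of $\Lambda$, and let $\eta:\com\to\com$ be the real linear extension of the quasi-period map. For $z\in\com$ put
$$\kappa_z(x)=\sigma(x+z)\exp\big(-\eta(z)(x+z/2)\big).$$
The transformation law of $\sigma$ gives, for $\lambda\in\Lambda$,
\begin{equation}\label{lift}
\kappa_{z+\lambda}=\psi(\lambda)\exp\big((\eta(\lambda)z-\eta(z)\lambda)/2\big)\,\kappa_z,
\end{equation}
where $\psi(m\lambda_1+n\lambda_2)=(-1)^{m+n+mn}$ in a basis of $\Lambda$.

Suppose that $z$ lifts a point $t\in C[N]$. By (\ref{lift}) and the Legendre relation, $t$ determines $\kappa_z$ up to a factor in $\mu_{2N}$. For $t\neq0$ we also have:
\begin{equation}\label{divisor}
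\begin{split}
&(\kappa_z/\sigma)^N\text{ is a rational function on $C$ with divisor }N(-t)-N(0),\\
&(\kappa_z/\sigma)(-z/2)=-1.
\end{split}
\end{equation}
Put $K_t=\kappa_z/\kappa_z(0)$ for $t\neq0$, and $K_0=\sigma$. For $t\neq 0$ we have $K_{-t}(x)=K_t(-x)$.

Let $T$ be a compact torus with character group $T^*$. We call a virtual complex representation $\xi=\sum_{a\in T^*} m_aL_a$ {\em balanced} if
$$\sum m_a\,a=0,\qquad \sum m_a\,a\otimes a=0.$$
Equivalently, $c_1(\xi)=c_2(\xi)=0$. Since $BT$ has no odd cohomology, a balanced representation has a unique string structure inducing its complex orientation. For $x\in\Hom(T^*,\com)$ write $a(x)$ for the value of $x$ on $a$, and put
$$\theta_\xi(x)=\prod_a\sigma(a(x))^{m_a}.$$
The character $a=0$ is omitted from all such products. If $\xi$ is balanced, the exponential factors cancel and
\begin{equation}\label{translate}
\theta_\xi(x+z)=\prod_a\kappa_{a(z)}(a(x))^{m_a}.
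\end{equation}
For $z\in\Hom(T^*,\Lambda)$ the signs $\psi$ cancel too. Thus $\theta_\xi$ is a rational function on $\Hom(T^*,C)$. For $t\in\Hom(T^*,C[N])$, equation (\ref{translate}) defines a constant $c(\xi,t)\neq0$ by
\begin{equation}\label{constant}
\theta_\xi(x+t)=c(\xi,t)\prod_aK_{a(t)}(a(x))^{m_a}.
\end{equation}

The functions $\theta_\xi$ and $(K_t/\sigma)^N$ are determined by their divisors and their leading terms at the origin. The Taylor coefficients of $\sigma$ lie in $\Q[c_4,c_6]$. Hence the series $K_t$ and the constants $c(\xi,t)$ are compatible with conjugation of $(C,\omega,t)$ by automorphisms of the field $\com$.

\subsection{Presentations}
Let $A=\Hom(C[N],U(1))\simeq(\Z/N)^2$. The characters of $A$ are the points of $C[N]$, and a homomorphism $A\to T$ is the same as an element $t\in\Hom(T^*,C[N])$.

Let $Y$ be a space with trivial $A$-action. By a {\em string $A$-bundle} on $Y$ we mean a virtual real $A$-bundle $W$ of even rank with a string structure over $BA\times Y$. If $Y$ is a point we call it a string representation. A {\em presentation} of a string representation $W$ consists of a balanced representation $\xi$ of a torus $T$, a homomorphism $t:A\to T$, and a stable isomorphism of real virtual representations $W\simeq t^*\xi$ which respects the string structures.

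\begin{lemma}\label{existence}
Every string representation of $A$ has a presentation.
\end{lemma}
\begin{proof}
Identify $A$ with the $N$-torsion of $T=U(1)^2$, and let $u,v$ be the standard basis of $T^*$.

We first ignore the string structures. If $N$ is even, $A$ has three nontrivial real characters. Their multiplicities in $W$ have the same parity, since $w_1(W)=0$. If they were odd, $w_2(W)$ would have a nonzero K\"unneth component in $H^1(\Z/N;\Z/2)^{\otimes2}$. So they are even, and $W\simeq\xi|_A$ for some virtual complex representation $\xi$ of $T$.

As $w_2(W)=0$, we have $c_1(\xi)\in2T^*+NT^*$. By adding terms $L_{-a}-L_a$ and $L_{Na}-1$ we arrange that $c_1(\xi)=0$. Then $c_2(\xi)$ restricts to $-\frac{p_1}{2}(W)=0$, so $c_2(\xi)\in N\cdot \mathrm{Sym}^2T^*$. The representation $(1-L_{Na})(1-L_b)$ is zero on $A$ and has $c_1=0$ and $c_2=-Nab$. By adding such terms we make $\xi$ balanced.

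It remains to match the structures. The orientation is changed by a reflection in a trivial summand. For a real character $\chi$, the automorphism $-1$ of a summand $\chi\oplus1$ changes the spin structure by $\chi\in H^1(A;\Z/2)$. So we may assume that the spin structures agree. The string structures then differ by an element of $H^3(A;\Z)\simeq\Z/N$. Consider the balanced representation
$$\xi_1=(1-L_{Nu})(1-L_v)-(1-L_u)(1-L_{Nv}).$$
The bundles $L_{Nu}$ and $L_{Nv}$ are trivialized over $BA$. Let $\tau_u,\tau_v\in H^2(BT,BA)$ be their relative Chern classes. The induced trivialization of $\xi_1$ has relative Chern classes $c_1=0$ and $c_2=u\tau_v-\tau_uv$. Up to sign, the latter is the coboundary of the class in $H^3(A;\Z)$ which compares the string structure of $\xi_1|_A\simeq0$ with the trivial one. The torus bundle $BA\to BT$ has the cochain model
$$\Z[u,v]\otimes{\textstyle\bigwedge}[s_u,s_v],\qquad ds_u=Nu,\quad ds_v=Nv.$$
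In this model the class in question is $\pm(us_v-s_uv)$, which generates $H^3(A;\Z)$. Adding a multiple of $\xi_1$ to $\xi$ finishes the proof.
\end{proof}

A presentation orients the fixed part $W^A$. Let $\ori(W^A)$ be the complexified orientation line, and let
$$c(W)\in\ori(W^A)$$
be $c(\xi,t)$ times this orientation.

\begin{proposition}\label{independence}
The element $c(W)$ does not depend on the presentation.
\end{proposition}

The proof is given in Section \ref{section:independence}. A presentation can be transported along a path. So for a string $A$-bundle $W$ on $Y$, the elements $c(W_y)$ form a nowhere zero flat section $c(W)$ of $\ori(W^A)$.

Equation (\ref{lift}) shows that $c(\xi_1,t)$ is the Weil pairing of $u(t)$ and $v(t)$, up to inversion. Thus a change of string structure multiplies $c(W)$ by the usual phase of discrete torsion; compare \cite{af}.

\subsection{The genus}\label{section:genus}
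A string $A$-bundle has an isotypic decomposition $W=\bigoplus W_{[t]}$ over the classes $[t]\in C[N]/\pm1$. If $2t\neq0$, the choice of $t$ makes $W_{[t]}$ complex, and we let $x_{t,i}$ be its Chern roots. If $2t=0$, we let $\pm x_{t,i}$ be the Chern roots of its complexification. Put
$$\Phi(W)=\prod_i\frac{\sigma(x_{0,i})}{x_{0,i}}\ \prod_{[t]\neq0}\prod_iK_t(x_{t,i})\ \in H^*(Y;\com),$$
extended multiplicatively to virtual bundles.

Now let $G,M,V$ be as in the introduction, and take $N=|G|$. Commuting pairs in $G$ correspond to homomorphisms $\varphi:A\to G$. On the fixed locus $M^\varphi$, the bundle $W=TM-V$ is a string $A$-bundle with $W^A=TM^\varphi-V^A$. We define
\begin{equation}\label{sector}
Z_\varphi=\int_{M^\varphi}\frac{e(V^A)}{c(W)\,\Phi(W)},\qquad Z(M,V,G)=\frac1{|G|}\sum_{\varphi:A\to G}Z_\varphi.
\end{equation}
The Euler class has coefficients in $\ori(V^A)$, so the integrand has coefficients in $\ori(TM^\varphi)$.

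The sum $Z$ depends only on $(C,\omega)$. It is holomorphic and has weight $d/2$. Take $\Lambda=2\pi i(\Z\tau+\Z)$ and $z=2\pi i(a\tau+b)\notin\Lambda$ with $a,b$ rational and $0\leq a<1$. The product formula for $\sigma$ shows that, as $q\to0$, the Taylor coefficients of $K_t$ stay bounded and
\begin{equation}\label{cusp}
|\kappa_z(0)|\asymp|q|^{a(a-1)/2}.
\end{equation}
So $Z$ is meromorphic at the cusp. By Section \ref{section:theta} it commutes with automorphisms of $\com$. Therefore
\begin{equation}\label{rational}
Z(M,V,G)\in\MF_{d/2}\otimes\Q.
\end{equation}

\section{Abelian case}\label{section:abelian}
In this section we obtain the class $c(W)\Phi(W)$ of a string $A$-bundle from a Thom class in Morava $E$-theory. Fix a prime $p$ and write $N=p^rN'$ with $p\nmid N'$.

\subsection{Supersingular curves}
Let $C_0$ be a supersingular elliptic curve over $\overline{\mathbb F}_p$, and put $\Gamma=\mathrm{Aut}(C_0)$. Let $\Witt$ be the ring of Witt vectors of $\overline{\mathbb F}_p$, and let $C$ be the universal deformation of $C_0$ over $R=\Witt[[u_1]]$. There is a $K(2)$-local even periodic $E_\infty$-ring $E$ with $\pi_0E=R$ and formal group $\widehat C$. The group $\Gamma$ acts on $E$, and there is a map of $E_\infty$-rings $\TMF\to E^{h\Gamma}$; see \cite{behrens}.

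Fix a Weierstrass equation for $C$, with invariant differential $\omega$ and local parameter $y$ at the origin. We use $\omega\in\pi_2E$ to identify $\pi_{2k}E$ with $R$. Fix also an embedding in $\com$ of an algebraic closure of the fraction field of $R$. Then Section \ref{section:sectors} applies to $(C,\omega)$, and $R[[y]]\subset\com[[x]]$. Write $A=A_p\times A'$, where the factors are dual to $C[p^r]$ and $C[N']$.

We use the following results.
\begin{enumerate}
\item[(a)] String bundles have natural multiplicative Thom classes $U_\sigma$ in $\TMF$. Rationally, $U_\sigma$ is the ordinary Thom class multiplied by $\prod_i\sigma(x_i)/x_i$ \cite{ahr}.
\item[(b)] The ring $E^0(BA_p)$ represents homomorphisms from the dual of $A_p$ to $\widehat C$. Since $C_0$ is supersingular, $C[p^r]$ lies in $\widehat C$, and this inclusion gives a ring map $E^0(BA_p)\to\com$. For a finite $A_p$-spectrum $X$ there is a natural multiplicative isomorphism from
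$$E^*(X_{hA_p})\otimes_{E^0(BA_p)}\com$$
to the $2$-periodic complex cohomology of the geometric fixed points of $X$ \cite{hkr}. We call the image of a class its {\em character}.
\item[(c)] For a finite group $G$ there is a map $S^0\to L_{K(2)}\Sigma^\infty_+BG$. If $|G|$ divides $N$, the induced map $E^*(BG)\to E^*$ sends a class $I$ to
$$\frac1{|G|}\sum_{\beta:A_p\to G}I(\beta),$$
where $I(\beta)$ is the character of $\beta^*I$; see \cite{strickland} and \cite[Section 7]{ganter}.
\end{enumerate}

\begin{lemma}\label{coordinate}
Let $t\in C[N']$ be nonzero, with lift $z\in\com$. Then $e_t=\sigma/\kappa_z$ lies in $y\cdot R[[y]]^\times$, so it is a coordinate on $\widehat C$. It is determined by $t$ up to $\mu_{2N'}$. For $\gamma\in\Gamma$ we have $\gamma(e_t)\in\mu_{2N'}\cdot e_{\gamma t}$. If $2t=0$, then $e_t$ is odd.
\end{lemma}
\begin{proof}
Since $\mu_{2N'}\subset R$, equation (\ref{lift}) allows us to choose the lift. Choose it so that the point $z/2$ has order prime to $p$. Torsion points of order prime to $p$ are defined over $R$ and have distinct reductions. Thus $0$, $-t$ and $-z/2$ are disjoint sections of $C$.

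The relative divisor $N'(0)-N'(-t)$ is principal over the local ring $R$. A function with this divisor takes a unit value at $-z/2$, and we scale it so that this value is $(-1)^{N'}$. By (\ref{divisor}) it then equals $e_t^{N'}$. Hence $e_t^{N'}\in y^{N'}R[[y]]^\times$, and Hensel's lemma gives the first assertion. This description of $e_t^{N'}$ is preserved by $\Gamma$. Finally, $K_t$ is even when $2t=0$.
\end{proof}

\subsection{Thom classes}\label{section:thom}
We regard a Thom class of degree $n$ of a virtual bundle $W$ as an equivalence $S^W\wedge E\simeq\Sigma^nE$ of local systems of $E$-modules. Thom classes can therefore be multiplied and divided.

A coordinate $e$ on $\widehat C$ gives multiplicative Thom classes of degree $0$ for complex bundles, such that the Euler class of a line bundle is $e$. If $p$ is odd and $e$ is odd, these extend to oriented real bundles of even rank.

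For each nonzero class $[t]\in C[N']/\pm1$ choose a representative $t$ and a coordinate $e_t$ as in Lemma \ref{coordinate}. Denote the corresponding Thom classes by $U_t$. Let $W$ be a string $A$-bundle of rank $d$ on a finite complex $Y$, and let
$$W=W^{A'}\oplus\bigoplus_{[t]\neq0}W'_{[t]}$$
be its decomposition under $A'$. If $t$ has order two, which forces $p$ to be odd, then $W'_{[t]}$ has even rank by Lemma \ref{existence}. In that case we assume that an orientation of $W'_{[t]}$ is given. Define
\begin{equation}\label{thom}
U(W)=U_\sigma(W)\Big/\prod_{[t]\neq0}U_t(W'_{[t]}).
\end{equation}
This is a Thom class of degree $d$ for $W^{A'}$ over $BA_p\times Y$. Its character is a cohomology class on the Thom spectrum of $W^A$. Using the ordinary Thom isomorphism, we write it as
$$\eps(W)\in H^*(Y;\ori(W^A)).$$
Let $\eps_0(W)$ be the component of degree zero. The class $\eps$ is natural and multiplicative, so $\eps_0(W)$ is nowhere zero.

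\begin{proposition}\label{comparison}
\hfill
\begin{enumerate}
\item We have $\eps(W)=\eps_0(W)\,\Phi(W)$.
\item Let $Y$ be a point, and let $(\xi,t)$ be a presentation of $W$. Let $t'$ be the prime-to-$p$ part of $t$. Then, in the orientations given by the presentation,
$$\frac{c(\xi,t)}{\eps_0(W)}=\frac{c(\xi,t')}{\eps_0(W|_{A'})}\in\mu_{2N'}.$$
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\xi$ be a balanced representation of $T$. Let $t=s+t'$ be a homomorphism $A\to T$, where $s$ has $p$-power order. These data define a string $A$-bundle $W_\xi$ on $BT$, whose string structure is pulled back along $BA\times BT\to BT$. We compute $\eps(W_\xi)$, working on finite skeleta.

The class (\ref{thom}) is pulled back from a Thom class on $BT$ of $\sum_{a(t')=0}m_aL_a$. Write this Thom class as $g$ times the one given by the coordinate $y$, with $g\in E^0(BT)^\times$. Comparing Euler classes and using (a) and (\ref{translate}), we get
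\begin{equation}\label{euler}
g(x)\prod_{a(t')=0}y(a(x))^{m_a}=\zeta^{-1}\,\theta_\xi(x+t'),\qquad\zeta\in\mu_{2N'}.
\end{equation}
Here we used that $e_t(-x)$ and $e_{-t}(x)$ agree up to $\mu_{2N'}$. The number $\zeta$ depends on $\xi$, on $t'$ and on the choices made above. It does not depend on $s$.

By (\ref{euler}), the series $g$ is the expansion of a rational function on $\Hom(T^*,C)$. Passing to characters replaces $x$ by $x+s$, that is, it expands this function at $s$. A line $L_a$ with $a(t')=0$ contributes $y(a(x+s))$ if $a(s)\neq0$, and $y(a(x))/a(x)$ if $a(s)=0$. Therefore
\begin{equation}\label{torus}
\eps(W_\xi)=\zeta^{-1}\,\theta_\xi(x+t)\prod_{a(t)=0}a(x)^{-m_a}=\zeta^{-1}c(\xi,t)\,\Phi(W_\xi).
\end{equation}
Applying this to $t$ and to $t'$ proves (2). It also proves (1) for the bundles $W_\xi$.

To prove (1) in general, consider the additive characteristic class
$$\delta(W)=\log\big(\eps(W)/\eps_0(W)\big)-\log\Phi(W).$$
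String $A$-bundles are classified by the homotopy fibre of the infinite loop map
$$\prod_{[t]\in C[N]/\pm1}B_{[t]}\longrightarrow\mathrm{Map}(BA,\tau_{\leq4}BO).$$
Here $B_{[t]}$ classifies the summand $W_{[t]}$, and its components are copies of $BU$ or $BO$. The orientations in Section \ref{section:thom} only replace this fibre by a finite cover. The target has the single rational homotopy group $\pi_4\otimes\Q=\Q$, which is detected by $p_1$. It follows that every additive characteristic class of positive degree is a linear combination of components of the Chern characters of the $W_{[t]}$.

Thus there are power series $\delta_t(x)$, for $t\in C[N]$, such that $\delta(W)=\sum_{[t],i}\delta_t(x_{t,i})$. They satisfy $\delta_t(0)=0$ and $\delta_{-t}(x)=\delta_t(-x)$. Take $T=U(1)^3$ and $\xi=(1-L_1)(1-L_2)(1-L_3)$. By (\ref{torus}),
$$\sum_{J\subset\{1,2,3\}}(-1)^{|J|}\,\delta_{t_J}(x_J)=0\qquad\text{for all }t_1,t_2,t_3\in C[N],$$
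where $t_J=\sum_{j\in J}t_j$ and $x_J=\sum_{j\in J}x_j$.

Applying $\partial_1\partial_2\partial_3$ shows that $\delta_t=b_tx^2+\ell_tx$. The coefficient of $x_2x_3$, with $t_2=t_3=0$, gives $b_t=b_0$. The coefficient of $x_3$, with $t_3=0$, gives $\ell_{t_1+t_2}=\ell_{t_1}+\ell_{t_2}$. Since $C[N]$ is finite, $\ell_t=0$. Hence $\delta(W)=b_0\,p_1(W)=0$.
\end{proof}

\subsection{Proof of Proposition \ref{independence}}\label{section:independence}
We use induction on $N$. For $N=1$, the element $c(W)$ is the orientation of $W$.

Let $N>1$. By (\ref{lift}) and (\ref{translate}), the values of $c(W)$ given by two presentations differ by a factor in $\mu_{2N}$. This factor is constant when $C$ moves in a family with trivialized $N$-torsion. So it is enough to prove the statement, for all $W$, on a single curve.

Take $p=2$ if $N$ is even, and any prime divisor $p$ of $N$ otherwise. Use the curve $C$ of this section. Since $N'$ is odd, no auxiliary orientations occur. Proposition \ref{comparison}(2) gives
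$$c(W)=\eps_0(W)\cdot\frac{c(W|_{A'})}{\eps_0(W|_{A'})}.$$
The classes $\eps_0$ are defined without a presentation, and $c(W|_{A'})$ is independent of the presentation by induction. \qed

\section{General case}\label{section:general}
In this section we prove Theorem \ref{main}. We keep the notation of Section \ref{section:abelian}, with $N=|G|$ and $W=TM-V$. Let $P$ be a Sylow $p$-subgroup of $\Gamma$. It is the quaternion group of order $8$ for $p=2$, it has order $3$ for $p=3$, and it is trivial for $p\geq5$. Put $P_0=P\cap\{\pm1\}$.

\subsection{Fixed loci}
Consider the closed manifold
$$M'=\coprod_{\alpha:A'\to G}M^\alpha.$$
The group $G$ acts on it, conjugating the index $\alpha$. The group $P$ acts on $A'$, and hence on $M'$ by permuting the indices. These actions commute, and the natural map $M'\to M$ is $P$-invariant. We pull $W$ and $V$ back along this map.

Let $A'$ act on $W|_{M^\alpha}$ through $\alpha$. Then $W$ is a string $A'$-bundle on $M'_{hG}$, and
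$$W=W^{A'}\oplus\bigoplus_{[t]\neq0}W'_{[t]},\qquad W^{A'}=TM'-V^{A'}.$$
An element $\gamma\in P$ carries $W'_{[t]}$ to $W'_{[\gamma t]}$. If $2t\neq 0$, it carries the complex structure defined by $t$ to the one defined by $\gamma t$.

\begin{lemma}\label{free}
\hfill
\begin{enumerate}
\item The stabilizer in $P$ of a nonzero class $[t]\in C[N']/\pm1$ is $P_0$.
\item If $t$ has order two, then $W'_{[t]}$ is orientable on $M'_{hG}$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\gamma\in P$ has order $2$, $3$ or $4$, then the isogeny $1-\gamma$ has degree $4$, $3$ or $2$ respectively. This is a power of $p$, so $P$ acts freely on $C[N']\setminus\{0\}$. If $\gamma t=\pm t$, then $\gamma^2=1$, and so $\gamma\in P_0$. This proves (1).

Let $t_1,t_2,t_3$ be the points of order two, with classes $\chi_1,\chi_2,\chi_3$ in $H^1(A';\Z/2)$. The bundles $W'_{[t_i]}$ have even rank. So the component of $w_2(W)$ in $H^1(BA')\otimes H^1(M'_{hG})$ is $\sum_i\chi_i\otimes w_1(W'_{[t_i]})$. It vanishes, and hence the three classes $w_1(W'_{[t_i]})$ are equal. Their sum is $w_1(W)+w_1(W^{A'})$. This is zero, because $c(W)$ is a nowhere zero flat section of $\ori(W^{A'})$. This proves (2).
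\end{proof}

\subsection{Orientation}
Let $B=M'_{h(G\times P)}$. The action of $P$ makes $E$ a local system of $E_\infty$-rings on $B$. By a $P$-equivariant Thom class we mean a Thom class over $B$ for this local system.

\begin{proposition}\label{equivariant}
For suitable choices in Section \ref{section:thom}, the Thom class $U(W)$ of $W^{A'}$ over $M'_{hG}$ lifts to a $P$-equivariant Thom class of degree $d$.
\end{proposition}
\begin{proof}
The class $U_\sigma(W)$ is pulled back from a $\TMF$-Thom class on $M_{hG}$. It lifts by means of the maps $B\to M_{hG}$ and $\TMF\to E^{hP}$. It remains to lift the denominator of (\ref{thom}).

Choose a set $S\subset C[N']$ representing the $P$-orbits of nonzero classes $[t]$. For $t\in S$ choose $e_t$. If $t$ has order two, choose also an orientation of $W'_{[t]}$, using Lemma \ref{free}(2). We claim that $U_t(W'_{[t]})$ lifts to a Thom class of degree $0$ over
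$$\widetilde B=M'_{h(G\times P_0)}.$$
For odd $p$ there is nothing to prove.

Let $p=2$. Then $-1$ acts conjugate linearly on $W'_{[t]}$, which is therefore a Real virtual bundle in the sense of Atiyah. On $E$ it acts by the formal inverse. Let $\varrho$ be the real regular representation of $P_0$. By Hahn--Shi \cite{hs}, $E$ is Real oriented and the restriction maps $\pi_{k\varrho}^{P_0}E\to\pi_{2k}E$ are isomorphisms. Consequently every coordinate on $\widehat C$ is the underlying class of a Real orientation multiplied by a unit of $\pi^{P_0}_\varrho E$. A Real orientation gives a Thom class of degree $n\varrho$ for a Real bundle of rank $n$ \cite{hk}. Multiplying by the $n$-th power of the unit proves the claim.

Let $\pi:\widetilde B\to B$ be the covering map. By Lemma \ref{free}(1),
$$\bigoplus_{[t]\neq0}W'_{[t]}=\pi_*\Big(\bigoplus_{t\in S}W'_{[t]}\Big).$$
A Thom class of degree $0$ is an equivalence with the unit $E$-module. Since $E$ is a local system of $E_\infty$-rings on $B$, we may take the tensor product of such equivalences over the fibres of $\pi$. This gives a Thom class of degree $0$ for the left side over $B$. Its restriction to $M'_{hG}$ is
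$$\prod_{t\in S}\ \prod_{\gamma\in P/P_0}\gamma\cdot U_t(W'_{[t]}).$$
The factor indexed by $(t,\gamma)$ is the Thom class of $W'_{[\gamma t]}$ given by the coordinate $\gamma(e_t)$. By Lemma \ref{coordinate}, this coordinate is an allowed choice of $e_{\gamma t}$.
\end{proof}

\subsection{Computation}
We first correct a root of unity. Regard $W$ as a string $A'$-bundle on $M'_{hG}$, and put
$$\zeta=c(W)/\eps_0(W).$$
By Lemma \ref{existence} and Proposition \ref{comparison}(2), this is a locally constant $G$-invariant function $M'\to\mu_{2N'}\subset\Witt$.

It is also $P$-invariant. Indeed, consider a component on which $W^{A'}$ has rank $d-2n$. The element $\eps_0(W)\,\omega^{-n}$ is the restriction of $U(W)$ to a fibre, so it is $P$-equivariant by Proposition \ref{equivariant}. The element $c(W)\,\omega^{-n}$ is independent of $\omega$, and it is $P$-equivariant by the last paragraph of Section \ref{section:theta}. Finally, $P$ acts trivially on $\Witt$.

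The ring $\pi_0E^{hP}$ is a $\Witt$-algebra. So $U=\zeta\cdot U(W)$ is again a $P$-equivariant Thom class.

\begin{proposition}\label{local}
The element $Z(C,\omega)\,\omega^{d/2}$ lies in the image of $\pi_dE^{hP}\to\pi_dE$.
\end{proposition}
\begin{proof}
Compose the $(G\times P)$-equivariant Pontryagin--Thom map, the zero section of $V^{A'}$, and the Thom class $U^{-1}$:
$$S^0\longrightarrow (M')^{-TM'}\longrightarrow (M')^{-W^{A'}}\longrightarrow\Sigma^{-d}E.$$
This gives an element of $\pi_d(E^{BG})^{hP}$. Let $I\in E^{-d}(BG)$ be its underlying class. The map $E^{BG}\to E$ in (c) is precomposition with a fixed map of spectra, so it is $P$-equivariant. Hence
\begin{equation}\label{sum}
\frac1{|G|}\sum_{\beta:A_p\to G}I(\beta)
\end{equation}
comes from $\pi_dE^{hP}$.

By (b), we may compute $I(\beta)$ on geometric fixed points. The fixed locus of $\beta$ in $M'$ is the disjoint union of the $M^\varphi$, where $\varphi=(\beta,\alpha):A\to G$ and $\alpha$ runs over the homomorphisms commuting with $\beta$. On geometric fixed points, the first two maps above become the Pontryagin--Thom map of this locus and the zero section of $V^A$. Thus
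$$I(\beta)=\sum_{\varphi=(\beta,\alpha)}\int_{M^\varphi}\frac{e(V^A)}{\zeta\,\eps(W)},$$
where $W$ is now regarded as a string $A$-bundle on $M^\varphi$. Proposition \ref{comparison} says that $\zeta\,\eps(W)=c(W)\Phi(W)$. So the summand is $Z_\varphi$, and (\ref{sum}) equals $Z(C,\omega)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By (\ref{rational}), $Z$ is a rational modular form. By Proposition \ref{local}, its value on $(C,\omega)$ lies in $R$. The curve $C$ modulo $p$ has transcendental $j$-invariant, so no nonzero element of $\MF_{d/2}/p$ vanishes on it. Therefore $Z$ is $p$-integral. This holds for every $p$, so $Z\in\MF_{d/2}$.

Let $Q$ be the cokernel of $\pi_d\TMF\to\MF_{d/2}$. By (\ref{image}), it is the $\Z[j]$-module
$$Q\simeq\begin{cases}\Z[j]/(j,\,24/\gcd(k,24))&\text{if }d=24k,\\ \mathbb F_2[j]&\text{if }d\equiv4\pmod8,\\ 0&\text{otherwise.}\end{cases}$$
We must show that $Z$ vanishes in $Q_{(p)}$ for $p=2$ and $p=3$.

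The element $Z(C,\omega)\,\omega^{d/2}$ is $\Gamma$-invariant, and $[\Gamma:P]$ is prime to $p$. By Proposition \ref{local} and the transfer, it comes from $\pi_dE^{h\Gamma}$. For $p=2,3$ the only supersingular curve has $j=0$, and $E^{h\Gamma}$ is obtained from $\TMF$ by extending scalars to $\Witt$ and completing at $(p,j)$ \cite{behrens}. The groups $\pi_d\TMF$ are finitely generated over $\Z[j]$. Hence the cokernel of
$$\pi_dE^{h\Gamma}\longrightarrow(\pi_dE)^\Gamma=\MF_{d/2}\otimes_{\Z[j]}\Witt[[j]]$$
is $Q\otimes_{\Z[j]}\Witt[[j]]$. In each of the cases above, $Q_{(p)}$ injects into this module. So $Z$ vanishes in $Q_{(p)}$, and $Z$ lies in the image of $\pi_d\TMF$.

Statements (1) and (2) follow at once. For (3) it remains to note that the constant term of $j^m$ is divisible by $24$ when $m>0$. Indeed $j^m\equiv E_2\Delta^{-m}\pmod{24}$, where $E_2$ is the Eisenstein series of weight two. The series $-mE_2\Delta^{-m}=q\frac{d}{dq}\Delta^{-m}$ has no constant term. \qed

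\subsection{Proof of Corollary \ref{mckay}}
If $V=0$, then $c(W)$ is a root of unity times a product of nonnegative powers of the values $\kappa_z(0)$. By (\ref{cusp}), $Z$ is holomorphic at the cusp. By Theorem \ref{main} and (\ref{image}), it comes from $\pi_d\tmf$. The map $\pi_dM\mathrm{String}\to\pi_d\tmf$ is surjective \cite{hopkins,dev}. \qed

\section{Free fermion orbifolds}\label{section:fermions}
In this section $M$ is a point. Theorem \ref{main} then applies to every even-dimensional real representation $V$ of a finite group for which $w_1$, $w_2$ and $\frac{p_1}{2}$ vanish. The following case needs no hypothesis on characteristic classes.

\begin{proposition}\label{fermions}
Let $\rho$ be an $n$-dimensional representation of a finite group $G$ over $\Q$, and let $V=\rho\otimes\mathbb R^{24}$. Then $V$ admits a string structure. For every such structure, the constant term of $\Delta^nZ(\mathrm{pt},V,G)$ is divisible by $24/\gcd(n,24)$.
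\end{proposition}
\begin{proof}
The representation $V$ underlies the complex representation $12\rho_\com$. We have $2c_1(\rho_\com)=0$, and $12c_2(\rho_\com)=0$ by \cite{em}. So $c_1$ and $c_2$ of $12\rho_\com$ vanish, and $V$ is string. Now apply Theorem \ref{main} with $d=-24n$.
\end{proof}

For example, let $G=\{\pm1\}$ and let $\rho$ be the sign character. Then $V$ is the restriction of the balanced representation
$$\xi=7L_u+5L_{-u}-2L_{2u}-L_{-2u}+3$$
of $U(1)$, and $\theta_\xi(x)=\sigma(x)^{12}/\sigma(2x)^3=-\wp'(x)^{-3}$. The trivial sector contributes zero. The other three sectors correspond to the points $t_i$ of order two, and (\ref{constant}) gives $c(\xi,t_i)=r_i^3$ with $r_i=2/\wp''(t_i)$. Since $r_1+r_2+r_3=0$ and $r_1r_2r_3=-16/\Delta$, we obtain
$$Z=\pm\tfrac12(r_1^3+r_2^3+r_3^3)=\pm\tfrac32\,r_1r_2r_3=\mp24\,\Delta^{-1},$$
where the sign depends on the orientation. This is the Witten index $24$ of Duncan's theory. It shows that the factor $24$ in Proposition \ref{fermions} is sharp for $n=1$.

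\begin{remark}
\hfill
\begin{enumerate}
\item For $H\subset S_n$, take $G=\{\pm1\}\wr H$ with its signed permutation representation. This gives the permutation orbifold by $H$ of $n$ copies of Duncan's theory. Symmetric and alternating groups $H$ are studied in \cite{akl}. Proposition \ref{fermions} applies to every $H$ and every choice of discrete torsion. Theorem \ref{main} applies in the same way to every subgroup of $\mathrm{Co}_0\wr S_n$ on which $\mathbb R^{24n}$ is string.
\item The extremal partition function of central charge $48$ is $q^{-2}+1+O(q)$. As observed in \cite{lp}, it violates the divisibility conjecture. Theorem \ref{main} shows that it is not of the form $\Delta^4Z(M,V,G)$ for any $G$, $M$ and $V$, since the constant term would be divisible by $6$.
\item The theorem concerns the genera (\ref{sector}) of global quotients. We do not prove the divisibility conjecture for theories without such a description, for instance for an arbitrary holomorphic vertex operator algebra.
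\end{enumerate}
\end{remark}

\begin{thebibliography}{99}

\bibitem{akl} J. Albert, J. Kaidi, Y.-H. Lin, {\em Topological modularity of Supermoonshine}, Prog. Theor. Exp. Phys. (2023).

\bibitem{aot} J. Albert, M. Okada, Y. Tachikawa, {\em The art of orbifolding by huge non-abelian groups}, arXiv:2610.36024.

\bibitem{af} M. Ando, C. French, {\em Discrete torsion for the supersingular orbifold sigma genus}, in: Elliptic cohomology, London Math. Soc. Lecture Note Ser. 342, 2007.

\bibitem{ahr} M. Ando, M. Hopkins, C. Rezk, {\em Multiplicative orientations of $KO$-theory and of the spectrum of topological modular forms}, preprint, 2010.

\bibitem{behrens} M. Behrens, {\em The construction of tmf}, in: Topological modular forms, Math. Surveys Monogr. 201, Amer. Math. Soc., 2014.

\bibitem{be} D. Berwick-Evans, {\em Equivariant elliptic cohomology, gauged sigma models, and discrete torsion}, Trans. Amer. Math. Soc. 375 (2022).

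\bibitem{br} R. Bruner, J. Rognes, {\em The Adams spectral sequence for topological modular forms}, Math. Surveys Monogr. 253, Amer. Math. Soc., 2021.

\bibitem{dev} S. Devalapurkar, {\em The Ando--Hopkins--Rezk orientation is surjective}, arXiv:1911.10534.

\bibitem{dlm} C. Dong, K. Liu, X. Ma, {\em On orbifold elliptic genus}, in: Orbifolds in mathematics and physics, Contemp. Math. 310, 2002.

\bibitem{duncan} J. Duncan, {\em Super-moonshine for Conway's largest sporadic group}, Duke Math. J. 139 (2007).

\bibitem{em} B. Eckmann, G. Mislin, {\em Chern classes of group representations over a number field}, Compositio Math. 44 (1981).

\bibitem{gjf} D. Gaiotto, T. Johnson-Freyd, {\em Holomorphic SCFTs with small index}, Canad. J. Math. 74 (2022).

\bibitem{ganter} N. Ganter, {\em Orbifold genera, product formulas and power operations}, Adv. Math. 205 (2006).

\bibitem{gppv} S. Gukov, D. Pei, P. Putrov, C. Vafa, {\em 4-manifolds and topological modular forms}, J. High Energy Phys. (2021).

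\bibitem{hs} J. Hahn, X. D. Shi, {\em Real orientations of Lubin--Tate spectra}, Invent. Math. 221 (2020).

\bibitem{hopkins} M. Hopkins, {\em Algebraic topology and modular forms}, Proceedings of the ICM (Beijing, 2002), Vol. I.

\bibitem{hkr} M. Hopkins, N. Kuhn, D. Ravenel, {\em Generalized group characters and complex oriented cohomology theories}, J. Amer. Math. Soc. 13 (2000).

\bibitem{hk} P. Hu, I. Kriz, {\em Real-oriented homotopy theory and an analogue of the Adams--Novikov spectral sequence}, Topology 40 (2001).

\bibitem{lp} Y.-H. Lin, D. Pei, {\em Holomorphic CFTs and topological modular forms}, Comm. Math. Phys. 401 (2023).

\bibitem{ly} Y.-H. Lin, M. Yamashita, {\em Topological elliptic genera I: the mathematical foundation}, arXiv:2412.02298.

\bibitem{st} S. Stolz, P. Teichner, {\em Supersymmetric field theories and generalized cohomology}, Proc. Sympos. Pure Math. 83, Amer. Math. Soc., 2011.

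\bibitem{strickland} N. Strickland, {\em $K(n)$-local duality for finite groups and groupoids}, Topology 39 (2000).

\end{thebibliography}

\end{document}
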